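\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{On the one force--one solution principle for convex Hamilton-Jacobi equations in the whole space}
\author{Claude}
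\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the one force--one solution principle on the real line for randomly forced Hamilton-Jacobi equations, with or without viscosity, for every strictly convex Hamiltonian of power growth. For each slope there is almost surely a unique entire solution, and it attracts all data having that slope. The forcing is homogeneous in space and independent over unit time intervals, as kicks and white in time noises are. For such forcings this settles the one-dimensional case of a conjecture of Bakhtin and Khanin. In every dimension, we construct stationary entire solutions with any prescribed slope. The proofs are based on bending optimal trajectories, which gives almost Lipschitz estimates at large scales and the strict convexity of the effective Hamiltonian.
\end{abstract}

\section{Introduction}

This paper is concerned with the long time behavior of Hamilton-Jacobi (HJ) equations
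\begin{equation}\label{hj}
-\partial_t u-\sigma\Delta u+H(Du)=f(x,t)\qquad\text{on }\R^N\times\R,
\end{equation}
where $\sigma\ge0$, $H$ is convex, and $f$ is a random forcing whose law is invariant under space translations. We write the equation backward in time, as in optimal control. After reversing time, \eqref{hj} is a model of random growth of KPZ type, and for $H(\xi)=|\xi|^2/2$ the gradient of $u$ solves the stochastic Burgers equation. The slope of $u$ at spatial infinity is conserved. The \emph{one force--one solution principle} says that nothing else is remembered: for each slope $p$ there is almost surely one entire solution, up to constants, and it attracts the other solutions with slope $p$. Bakhtin and Khanin \cite{BK} conjectured that this holds in the whole space for general convex Hamiltonians, both for $\sigma>0$ and for $\sigma=0$.

On the torus the problem is well understood, see \cite{Sinai,EKMS,IK,DS}. On the line, the principle was proved for the inviscid Burgers equation with Poissonian forcing in \cite{BCK} and with kicks in \cite{B16}. The viscous Burgers equation is treated in \cite{BL} for kicks and in \cite{DGR} for white in time noise, and the KPZ equation in \cite{JRS}. These works use that $H$ is quadratic, through the exact Galilean invariance of the equation and, if $\sigma>0$, through the Hopf-Cole transform. For other Hamiltonians, the closest result we know is due to Drivas, Dunlap, Graham, La and Ryzhik \cite{DDGLR}. They consider kicked viscous conservation laws on the line, with at most quadratic flux and a diffusivity that may depend on the solution. They find a unique ergodic homogeneous invariant measure for each mean in an unbounded set, which is not identified. In higher dimension, stationary solutions of the viscous Burgers equation are known for $N\le3$ \cite{Dunlap}, and for weak forcing when $N\ge3$ \cite{Kifer}.

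Uniqueness of the entire solution is a Liouville theorem with a random right-hand side. When $f=0$ and $H(\xi)=|\xi|^\gamma$ with $\gamma>2$, a Liouville theorem was obtained by Cirant \cite{C} in his study of maximal $L^q$-regularity. His method is to bend the optimal flow of the control problem, and to show in this way that H\"older seminorms improve from a large cylinder to a smaller one. It needs neither an exact symmetry nor a linearizing transform, and we adapt it here to the random setting.

\smallskip
We now fix the assumptions. The Hamiltonian is \emph{strictly convex}, and for some $\gamma>1$ and $c_0,c_1>0$,
\begin{equation}\label{H}
c_0|\xi|^\gamma-c_1\le H(\xi)\le c_1(1+|\xi|^\gamma).
\end{equation}
Since $f$ may be singular in time, we describe it through its primitives
\[
W(x,j+s)=W_j(x,s)=\int_{(j+s,\,j+1]}f(x,dt),\qquad j\in\Z,\quad 0\le s<1 .
\]
The data of the problem are the $W_j$, and we suppose that
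\begin{equation}\label{W}
\begin{gathered}
(W_j)_{j\in\Z}\text{ are i.i.d. in }C([0,1];C^4_{loc}(\R^N)),\text{ with a law invariant under translations in }x,\\
\sup\nolimits_{s}\|W_0(\cdot,s)\|_{C^4(B_1)}\text{ has finite moments of all orders.}
\end{gathered}
\end{equation}
Kicks correspond to $W_j(x,s)=F_j(x)$. White in time noise $f=\partial_t\mathcal B$, where $\mathcal B$ is a Wiener process which is smooth and homogeneous in $x$, corresponds to $W_j(x,s)=\mathcal B(x,j+1)-\mathcal B(x,j+s)$. We assume no nondegeneracy, and no decay of correlations in space.

Equation \eqref{hj} means that on each strip $\R^N\times(j,j+1)$ the function $v=u-W$ solves
\begin{equation}\label{hjv}
-\partial_tv-\sigma\Delta v+H(Dv+DW)=\sigma\Delta W,\qquad v(\cdot,(j+1)^-)=u(\cdot,j+1).
\end{equation}
We work with the solution given by the control formula. Let $L$ be the Legendre transform of $H$, and let $\Xcal$ be the space of continuous functions on $\R^N$ with at most linear growth. For $g\in\Xcal$, $n\in\Z$ and $t<n$, set
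\begin{gather}
S_{t,n}g(x)=\inf_a\big\{J_{t,n}(x,a)+\Eb\, g(X_n)\big\},\qquad X_s=x-\int_t^sa_r\,dr+\sqrt{2\sigma}\,(B_s-B_t),\label{value}\\
J_{t,n}(x,a)=\Eb\Big[\sum_{s\in\Tcal(t,n)}W(X_s,s)+\int_t^n\big(L(a_s)-a_s\cdot DW(X_s,s)+\sigma\Delta W(X_s,s)\big)ds\Big].\nonumber
\end{gather}
Here $\Tcal(t,n)=\{t\}\cup(\Z\cap(t,n))$, the forcing is frozen, and $\Eb$ is the expectation with respect to an auxiliary Brownian motion $B$. Controls are progressively measurable for the filtration of $B_\cdot-B_t$, and satisfy $\Eb\int_t^n|a_s|^{\gamma'}ds<\infty$. If $f$ is a function, It\^o's formula reduces $J$ to the usual cost $\Eb\int(L(a_s)+f(X_s,s))ds$. Formula \eqref{value} gives a viscosity solution of \eqref{hjv}, and it represents every classical solution with at most linear growth (Lemma \ref{stab} and Remark \ref{classical}).

An \emph{entire solution} is a function $u$ such that $u(\cdot,n)\in\Xcal$ and $u(\cdot,t)=S_{t,n}u(\cdot,n)$ for all $n\in\Z$ and $t<n$. A sequence $(g_n)\subset\Xcal$ \emph{has slope $p$} if
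\[
\lim_{n\to+\infty}\ \sup_{x\in\R^N}\frac{|g_n(x)-g_n(0)-p\cdot x|}{n+|x|}=0 .
\]
This is the case if $g_n=g$ and $g(x)=p\cdot x+o(|x|)$. An entire solution $u$ has slope $p$ if the sequence $u(\cdot,n)$ does. Finally, a family of random functions $U$ is \emph{stationary} if its joint law with $W$ is preserved by
\[
(W,U)\mapsto\big(W(\cdot+y,\cdot+j),\ U(\cdot+y,\cdot+j)-U(y,j)\big),\qquad y\in\R^N,\ j\in\Z .
\]

Our main result is the following.

\begin{theorem}\label{main}
Let $N=1$, $\sigma\ge0$, and assume \eqref{H}, \eqref{W}. For every $p\in\R$ there is a stationary random function $U_p$, which is a measurable function of $W$, such that with probability one:
\begin{itemize}
\item[(i)] $U_p$ is an entire solution with slope $p$, and every entire solution with slope $p$ differs from $U_p$ by a constant;
\item[(ii)] for every sequence $(g_n)$ with slope $p$ and every $k\in\Z$,
\[
S_{k,n}g_n-S_{k,n}g_n(0)\to U_p(\cdot,k)-U_p(0,k)\qquad\text{locally uniformly, as }n\to\infty .
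\]
\end{itemize}
Moreover, $U_p(\cdot,k)-U_p(0,k)$ depends only on $(W_j)_{j\ge k}$.
\end{theorem}

The solutions in (i) and the data in (ii) may depend on the forcing in an arbitrary way. To our knowledge, the theorem is new for non-quadratic Hamiltonians, and also for the inviscid Burgers equation with white in time noise. It shows in particular that, for a constant diffusivity and under \eqref{H}, \eqref{W}, the set of means considered in \cite{DDGLR} is the whole line.

\begin{corollary}\label{invariant}
Let $N=1$, $p\in\R$ and $\Xcal_p=\{g\in\Xcal:\ g(0)=0,\ g(x)=px+o(|x|)\}$. The Markov chain $g\mapsto S_{0,1}g-S_{0,1}g(0)$ has exactly one invariant probability measure on $\Xcal_p$. This measure has stationary increments in $x$, and the chain converges to it in law from every point of $\Xcal_p$.
\end{corollary}

The first step towards Theorem \ref{main} is an existence result, which holds in every dimension and for forcings of any size.

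\begin{theorem}\label{exist}
Let $N\ge1$, $\sigma\ge0$, and assume \eqref{H}, \eqref{W}. There is a deterministic, strictly convex function $\Hb:\R^N\to\R$ with the following property. For every countable set $\Pcal\subset\R^N$ there exists, on an extension of the probability space, a stationary family $(U_p)_{p\in\Pcal}$ of entire solutions such that, almost surely, $U_p(0,0)=0$ and
\begin{equation}\label{asym}
U_p(x,j)=p\cdot x+\Hb(p)\,j+o(|x|+|j|)\qquad\text{as }|x|+|j|\to\infty,\quad (x,j)\in\R^N\times\Z .
\end{equation}
\end{theorem}

Two parts of the conjecture in \cite{BK} are not reached here. We do not prove uniqueness when $N\ge2$, and we do not treat forcings which are only mixing in time.

\smallskip
Section \ref{sec:osc} contains the oscillation estimates, and Section \ref{sec:conv} the strict convexity of $\Hb$. Theorem \ref{exist} is proved in Section \ref{sec:ex}. The one-dimensional Liouville theorem is the subject of Section \ref{sec:lio}, and Section \ref{sec:end} completes the proofs. Auxiliary facts on the forcing and on formula \eqref{value} are collected in Appendix \ref{app}.

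\medskip
\textbf{Strategy of the proofs.} In \cite{C}, the values of a solution at two points are compared by translating the optimal density along a path which is affine in time. The density is never differentiated, and the price of the operation is controlled by the energy of the optimal drift. We perform this bending on trajectories rather than on densities, so that $\sigma=0$ is allowed, and we use it three times.

First, we switch off the control on a short time interval, and bend the trajectory back onto the optimal one over a much longer interval. The mean energy on the short interval is then at most $C_*$ times the mean energy on the long one, up to a forcing term, and $C_*$ does not depend on the ratio of the lengths. This is our form of the improvement of H\"older seminorms of \cite{C}. Related estimates for minimizers appear in \cite{KKS,CC}. Second, we bend the initial point exactly as in \cite{C}. Together, these two steps show that the gradient of an entire solution with linear growth increases more slowly than any power.

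Third, we bend by $hs$ over the whole time horizon. The displacement is now large, so the change in the forcing cannot be estimated as in \cite{C}. However, each block $W_j$ can be translated separately without changing the law of the forcing, and only a displacement of size $|h|$ is then left in each block. This yields the strict convexity of $\Hb$. The use of shear invariance in law beyond quadratic Lagrangians is due to Bakhtin and Dow \cite{BD1,BD2}, who proved the differentiability of shape functions for directed polymers and for first-order HJ equations.

Entire solutions are then obtained by averaging finite horizon solutions in time. The limit could be a mixture of different slopes, and strict convexity rules this out. The same mechanism is used for Busemann functions in \cite{DH} and for correctors in \cite{CS}.

In dimension one, we trap the increments of a solution with slope $p$ between those of $U_r$ and $U_q$, where $r<p<q$. This scheme is familiar in planar percolation \cite{DH,GRS}, where it follows from the crossing of geodesics. For $\sigma>0$ and general $H$ there are no geodesics and no superposition principle. We use instead the fact that a single sign change of the difference of two solutions is preserved. To arrange a single sign change at time $n$, we have to modify $U_q$ by an amount which is only $o(n)$. The modification is invisible at time $0$ if the optimal trajectory reaches it with probability $O(1/n)$, and this is where the gradient estimate is needed.

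\medskip
\textbf{Notations.}
\begin{itemize}
\item $\gamma'=\gamma/(\gamma-1)$. Since $H$ is strictly convex and satisfies \eqref{H}, $L$ is convex, of class $C^1$, and
\begin{equation}\label{L}
c|a|^{\gamma'}-C\le L(a)\le C(1+|a|^{\gamma'}),\qquad |DL(a)|\le C(1+|a|^{\gamma'-1}).
\end{equation}
\item For $\zeta=(x,t)$ we write $|\zeta|=|x|+|t|$ and $\br{\zeta}=\br{x,t}=1+|\zeta|$.
\item $M(x,t)=1+\sup_{s\in[0,1]}\|W_j(\cdot,s)\|_{C^4(B_1(x))}$ for $j\le t<j+1$.
\item $\PP,\EE$ refer to the forcing, and $\Pb,\Eb$ to the auxiliary Brownian motion.
\item A control is \emph{almost optimal} if it achieves the infimum in \eqref{value} up to an error at most $1$.
\item $c,C$ are positive constants that may change at each occurrence. Unless we say otherwise, they depend only on $N,\sigma,H$ and the law of $W$. Further dependences are shown by subscripts.
\end{itemize}

\section{Oscillation estimates}\label{sec:osc}

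For a control $a$ issued from $(x,t)$ and $T>t$, let
\[
\Lambda_{t,T}(a)=\Eb\int_t^T|a_s|^{\gamma'}ds,\qquad
\Fcal_{t,T}(x,a)=\Eb\Big[\sum_{s\in\Tcal(t,T)}M(X_s,s)+\int_t^T(1+|a_s|)M(X_s,s)\,ds\Big].
\]
The terms of the cost which contain $W$ and refer to times in $[t,T)$ are bounded by $C\Fcal_{t,T}$. Lemma \ref{greedy} provides a random field $\Xi(x,t)\ge1$ such that $M^\gamma\le C\Xi$ and, for all $\delta>0$,
\begin{equation}\label{Fest}
\Fcal_{t,T}(x,a)\le\delta\Lambda_{t,T}(a)+C_\delta\big(T-t+\Xi(x,t)\big).
\end{equ}
This field is $1$-Lipschitz in $x$, and constant in $t$ on each interval $[j,j+1)$. Its law is invariant under translations by $\R^N\times\Z$, and it has moments of all orders. By the Borel-Cantelli lemma, almost surely
\begin{equation}\label{Xigrowth}
\sup_\zeta\ \br\zeta^{-\eps}\,\Xi(\zeta)<\infty\qquad\text{for all }\eps>0 .
\end{equation}
We fix a realization of the forcing for which this holds. By \eqref{L} and \eqref{Fest},
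\begin{equation}\label{Jest}
c\Lambda_{t,n}(a)-C\big(n-t+\Xi(x,t)\big)\le J_{t,n}(x,a)\le C\big(\Lambda_{t,n}(a)+n-t+\Xi(x,t)\big).
\end{equation}
In the rest of the section, $g\in\Xcal$, $u(\cdot,n)=g$, $u(\cdot,t)=S_{t,n}g$, and $t\le n-1$.

\begin{proposition}\label{lip}
Let $A\ge1$, and suppose that $|g(y)|\le A(n-t+|y-x|)$ for all $y$. Then, for all $\eps>0$ and $|y|\le1$,
\[
|u(x+y,t)-u(x,t)|\le C_\eps(n-t)^\eps\big(A^\gamma+\Xi(x,t)\big)|y| .
\]
\end{proposition}

The proof is split into three lemmas.

\begin{lemma}\label{energy}
Let $A\ge1$, $A_0\ge0$ and $\ell\in\R$. Suppose that one of the two inequalities
\[
g(y)\ge u(x,t)-A_0-A|y-x|,\qquad |g(y)-\ell|\le A_0+A|y-x|
\]
holds for all $y$. Then every almost optimal control at $(x,t)$ satisfies
\[
\Lambda_{t,n}(a)+\Eb|X_n-x|\le C\big(A_0+A^\gamma(n-t)+\Xi(x,t)\big).
\]
\end{lemma}

\begin{proof}
By Young's inequality, every control satisfies
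\begin{equation}\label{displ}
A\,\Eb|X_n-x|\le\delta\Lambda_{t,n}(a)+C_\delta A^\gamma(n-t).
\end{equation}
Under the first condition, almost optimality gives $J_{t,n}(x,a)\le1+A_0+A\,\Eb|X_n-x|$, and we conclude by \eqref{Jest} and \eqref{displ}. Under the second one, the control $a=0$ gives $u(x,t)\le\ell+A_0+C(A(n-t)+\Xi(x,t))$. The first condition then holds with $2A_0+C(A(n-t)+\Xi(x,t))$ in place of $A_0$.
\end{proof}

\begin{lemma}\label{improve}
Let $a$ be almost optimal at $(x,t)$, and set $e(\tau)=\tau^{-1}\Lambda_{t,t+\tau}(a)$. There are constants $C_*,R_0\ge2$ such that, for all $R\ge R_0$,
\begin{equation}\label{decay}
e(\tau)\le C_*\,e(R\tau)+C_R\,\Xi(x,t)\qquad\text{whenever }1\le\tau\le(n-t)/R .
\end{equation}
Consequently, $e(1)\le C_\eps(n-t)^\eps\big(e(n-t)+\Xi(x,t)\big)$ for all $\eps>0$.
\end{lemma}

\begin{proof}
Let $T=R\tau$, and define
\[
h=\frac1{T-\tau}\int_t^{t+\tau}a_s\,ds,\qquad
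\tilde a=\begin{cases}0&\text{on }[t,t+\tau),\\ a+h&\text{on }[t+\tau,t+T),\\ a&\text{on }[t+T,n].\end{cases}
\]
The vector $h$ is known at time $t+\tau$, so $\tilde a$ is admissible. The two trajectories coincide from time $t+T$ on. Jensen's inequality gives $\Eb|h|^{\gamma'}\le(R-1)^{-\gamma'}e(\tau)$, and therefore $\Lambda_{t,t+T}(\tilde a)\le CTe(T)$. We compare the costs of $a$ and $\tilde a$, using \eqref{Fest} with $\delta=1/R$ for both:
\[
\Eb\int_t^{t+\tau}L(a_s)\,ds\le\Eb\int_{t+\tau}^{t+T}\big(L(a_s+h)-L(a_s)\big)ds+C\tau e(T)+C_R\big(\tau+\Xi(x,t)\big).
\]
By \eqref{L}, $L(a+h)-L(a)\le C|h|(1+|a|^{\gamma'-1})+C|h|^{\gamma'}$. We apply H\"older's inequality and divide by $\tau\ge1$ to get
\[
c\,e(\tau)\le C\,e(\tau)^{1/\gamma'}\big(1+e(T)\big)^{1/\gamma}+CR^{1-\gamma'}e(\tau)+C\,e(T)+C_R\,\Xi(x,t),
\]
where $c$ and $C$ do not depend on $R$. For large $R$, Young's inequality gives \eqref{decay}.

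Now fix $R\ge R_0$ with $C_*\le R^\eps$, and let $m\ge0$ be the integer such that $R^m\le n-t<R^{m+1}$. Iterating \eqref{decay} we find $e(1)\le C_*^m\big(e(R^m)+C_R\Xi(x,t)\big)$. It remains to note that $C_*^m\le(n-t)^\eps$ and $e(R^m)\le R\,e(n-t)$.
\end{proof}

\begin{lemma}\label{bend}
Suppose that $\Lambda_{t,t+1}(a)\le E$ for all almost optimal controls at $(x,t)$. Then
\[
u(x+y,t)-u(x,t)\le C\big(E+\Xi(x,t)+|y|^{\gamma'}\big)\min\{|y|,1\}\qquad\text{for all }y\in\R^N .
\]
\end{lemma}

\begin{proof}
Let $a$ be optimal at $(x,t)$ up to an error $\eta\le1$. From the point $x+y$ we use the control $a^y=a+y1_{[t,t+1)}$. Its trajectory is $X_s+(t+1-s)_+\,y$, which coincides with $X_s$ from time $t+1$ on. Hence
\[
u(x+y,t)-u(x,t)\le\eta+J_{t,n}(x+y,a^y)-J_{t,n}(x,a),
\]
and only times in $[t,t+1)$ contribute to the last difference. If $|y|\le1$, the mean value theorem bounds it by $C|y|(\Lambda_{t,t+1}(a)+\Fcal_{t,t+1}(x,a))\le C|y|(E+\Xi(x,t))$. If $|y|>1$, we bound the two costs on $[t,t+1)$ separately, by \eqref{L}, \eqref{Fest} and $\Xi(x+y,t)\le\Xi(x,t)+|y|$. Then we let $\eta\to0$.
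\end{proof}

\begin{proof}[Proof of Proposition \ref{lip}]
Lemma \ref{energy} gives $e(n-t)\le C(A^\gamma+\Xi(x,t))$ for all almost optimal controls. The upper bound follows from Lemmas \ref{improve} and \ref{bend}. For the lower bound we exchange $x$ and $x+y$, noting that the assumption holds at $x+y$ with $2A$ in place of $A$.
\end{proof}

When $\sigma>0$, it may be impossible to steer a trajectory to a given point at a finite cost. For this reason we also need estimates for local averages. Let $G$ be the law of $\sqrt{2\sigma}(B_1-B_0)$, and write
\[
\bar u(x,j)=\int u(x+y,j)\,G(dy).
\]

\begin{lemma}\label{steer}
Let $k<k+m\le n$ be integers, and $x,x'\in\R^N$. Then
\begin{align}
\bar u(x,k)&\le\bar u(x',k+m)+C\big(m+m^{1-\gamma'}|x'-x|^{\gamma'}+\Xi(x,k)\big),\label{S1}\\
u(x,k)&\le\bar u(x,k+1)+C\,\Xi(x,k).\label{S2}
\end{align}
If $A\ge1$ and $u(y,k+1)\ge u(x,k)-A(1+|y-x|)$ for all $y$, then also
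\begin{equation}\label{S3}
u(x,k)\ge\bar u(x,k)-C\big(A^\gamma+\Xi(x,k)\big).
\end{equation}
\end{lemma}

\begin{proof}
We use throughout that $u(\cdot,k)=S_{k,k+m}u(\cdot,k+m)$, see Lemma \ref{stab}. Let $Z$ solve $dZ=-\frac12Z\,ds+\sqrt{2\sigma}\,dB$ with $Z_k=y$. The measure $G$ is invariant for this equation. From $(x+y,k)$, the control $a_s=\frac12Z_s-(x'-x)/m$ produces the trajectory $x+\frac{s-k}m(x'-x)+Z_s$. We estimate its cost by \eqref{Jest} and integrate with respect to $G(dy)$, which gives \eqref{S1}. The control $a=0$ gives \eqref{S2}. For \eqref{S3}, we apply Lemmas \ref{energy} and \ref{bend} on the interval $[k,k+1]$, and integrate the result with respect to $G(dy)$.
\end{proof}

\section{Strict convexity of the effective Hamiltonian}\label{sec:conv}

Let $u_n^p(\cdot,t)=S_{t,n}g$ with $g(x)=p\cdot x$. By \eqref{Jest} and \eqref{displ},
\begin{equation}\label{crude}
|u_n^p(x,t)-p\cdot x|\le C_p\big(n-t+\Xi(x,t)\big)\qquad\text{for }t\le n-1 .
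\end{equation}
Here and below, $C_p$ is locally bounded in $p$. We define
\[
\lambda_n(p)=-\frac1n\,\EE\,u_n^p(0,0),\qquad\Hb(p)=\limsup_{n\to\infty}\lambda_n(p).
\]
Since $u_n^p(0,0)$ is an infimum of affine functions of $p$, both $\lambda_n$ and $\Hb$ are convex. They are finite by \eqref{crude}, and thus continuous.

\begin{proposition}\label{convex}
For every $p\in\R^N$ and $\xi\ne0$ there is $c_{p,\xi}>0$ such that
\[
\lambda_n(p+\xi)+\lambda_n(p-\xi)-2\lambda_n(p)\ge c_{p,\xi}\qquad\text{for all }n\ge1 .
\]
In particular, $\Hb$ is strictly convex.
\end{proposition}

\begin{proof}
For $|h|\le1$, let $W^h_j(x,s)=W_j(x+jh,s)$. By \eqref{W}, $W^h$ has the same law as $W$. We indicate the dependence on the forcing in square brackets.

Let $a$ be optimal for $u_n^p(0,0)$ up to an error $\eta\le1$, and let $X$ be its trajectory. By Lemma \ref{energy} and \eqref{Fest},
\[
\Lambda_{0,n}(a)+\Fcal_{0,n}(0,a)\le C_p\big(n+\Xi(0,0)\big).
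\]
The trajectory of $a+h$ is $X_s-sh$. Along it, $W^h$ and its derivatives take the values that $W$ and its derivatives take at
\[
\big(X_s-(s-\lfloor s\rfloor)h,\ s\big).
\]
This point is within distance $|h|$ of $(X_s,s)$. Next, let
\[
\omega(r)=r+\sup_{a\in\R^N,\ |h|\le r}\frac{|DL(a+h)-DL(a-h)|}{1+|a|^{\gamma'}} .
\]
Since $DL$ is continuous and satisfies \eqref{L}, $\omega(r)\to0$ as $r\to0$. Moreover,
\[
L(a+h)+L(a-h)-2L(a)\le|h|\,\omega(|h|)(1+|a|^{\gamma'}).
\]
By Taylor's formula, the second differences in $h$ of the terms containing $W$ add up to at most $C|h|^2\Fcal_{0,n}(0,a)$. Therefore
\[
J_{0,n}[W^h](0,a+h)+J_{0,n}[W^{-h}](0,a-h)-2J_{0,n}[W](0,a)\le C_p|h|\,\omega(|h|)\big(n+\Xi(0,0)\big).
\]
We use $a\pm h$ as competitors for the slopes $p\pm\xi$. The terminal costs add up to
\[
(p+\xi)\cdot(\Eb X_n-nh)+(p-\xi)\cdot(\Eb X_n+nh)=2p\cdot\Eb X_n-2n\,\xi\cdot h .
\]
Letting $\eta\to0$, we obtain for almost every realization
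\[
u_n^{p+\xi}[W^h](0,0)+u_n^{p-\xi}[W^{-h}](0,0)-2u_n^p[W](0,0)\le-2n\,\xi\cdot h+C_p|h|\,\omega(|h|)\big(n+\Xi(0,0)\big).
\]
Taking expectations,
\[
\lambda_n(p+\xi)+\lambda_n(p-\xi)-2\lambda_n(p)\ge2\,\xi\cdot h-C_p|h|\,\omega(|h|).
\]
The right-hand side is positive if $h$ is a small positive multiple of $\xi$. Passing to the upper limit in $n$ gives $\Hb(p+\xi)+\Hb(p-\xi)\ge2\Hb(p)+c_{p,\xi}$.
\end{proof}

\section{Entire solutions with prescribed slope}\label{sec:ex}

This section is the proof of Theorem \ref{exist}. We describe the construction for one slope $p$, and allow constants to depend on $p$. Times are integers, and points of $\R^N\times\Z$ are denoted by $\zeta=(x,j)$.

\medskip
\textbf{1. Set-up.} Let $u=u_n^p$, extended by $u(x,j)=p\cdot x$ for $j\ge n$. The three estimates of Lemma \ref{steer} remain valid at all times. Indeed, $u=\bar u$ is linear for $j\ge n$, and if $k<n<k+m$ we apply \eqref{S1} up to the point where the segment from $(x,k)$ to $(x',k+m)$ reaches time $n$.

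We will use \eqref{S3} in the following form. Let $\zeta_0=(x_0,j_0)$ and $A\ge1$, and suppose that $u(\zeta)+A|\zeta-\zeta_0|$ attains its minimum over $\{j\ge j_0\}$ at $\zeta_1$. Then the assumption of \eqref{S3} holds at $\zeta_1$, so that
\begin{equation}\label{cone}
u(\zeta_0)\ge u(\zeta_1)+A|\zeta_1-\zeta_0|\ge\bar u(\zeta_1)+A|\zeta_1-\zeta_0|-C\big(A^\gamma+\Xi(\zeta_1)\big).
\end{equation}
The same is true for entire solutions.

Let $k$ be uniformly distributed in $\{0,\dots,n-1\}$ and independent of $W$. Define
\[
V_n(x,j)=u(x,k+j)-u(0,k),\qquad W^{(n)}=W(\cdot,k+\cdot).
\]
Note that $W^{(n)}$ has the law of $W$. Since the law of $u(x,j)-p\cdot x$ does not depend on $x$, a telescoping sum gives
\begin{equation}\label{mean}
\EE\big[\bar V_n(z,1)-\bar V_n(0,0)\big]=p\cdot z+\lambda_n(p)\qquad\text{for all }z\in\R^N .
\end{equation}

\medskip
\textbf{2. Compactness.}

\begin{lemma}\label{tight}
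There is a tight sequence of random variables $K_n\ge1$ such that, for all $(x,j)$,
\[
\Xi(x,k+j)\le K_n\br{x,j},\qquad|V_n(x,j)|\le CK_n^\gamma\br{x,j}.
\]
\end{lemma}

\begin{proof}
Let $\psi(j)=\bar u(0,j)$. By \eqref{S1}, $\psi(j+1)-\psi(j)\ge-C\,\Xi(0,j)$. By \eqref{crude}, $\EE[\psi(n)-\psi(-n)]\le Cn$. Since $\psi$ vanishes for $j\ge n$, it follows that
\[
\EE\sum_{j\ge-n}|\psi(j+1)-\psi(j)|\le Cn .
\]
The weak type $(1,1)$ bound for the Hardy-Littlewood maximal function on $\Z$ now yields
\[
\PP\Big(\sup_{j\ge-n,\ j\ne k}\frac{|\psi(j)-\psi(k)|}{|j-k|}>K\Big)\le\frac CK\qquad\text{for all }K>0 .
\]
For $j<-n$ we have $|\psi(j)-\psi(k)|\le C(|j-k|+\Xi(0,j)+\Xi(0,k))$, by \eqref{crude}. Finally, $\sup_{x,j}\Xi(x,k+j)/\br{x,j}$ is finite, and its law does not depend on $n$. Hence there is a tight sequence $K_n\ge1$ such that, for all $(x,j)$,
\[
|\psi(j)-\psi(k)|\le K_n|j-k|,\qquad\Xi(x,j)\le K_n\br{x,j-k}.
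\]

Let $m=\lfloor|x|\rfloor+1$. We apply \eqref{S1} from $(0,j-m)$ to $(x,j)$, and from $(x,j)$ to $(0,j+m)$. This gives
\[
|\bar u(x,j)-\psi(k)|\le CK_n\br{x,j-k}.
\]
By \eqref{S2}, $u(x,j)-\psi(k)\le CK_n\br{x,j-k}$ as well. For the lower bound we use \eqref{cone} with $A=C'K_n$ and $C'>|p|+1$. The minimum exists by \eqref{crude} and \eqref{Xigrowth}. We get
\[
u(\zeta_0)-\psi(k)\ge-CK_n\big(\br{x_0,j_0-k}+|\zeta_1-\zeta_0|\big)+A|\zeta_1-\zeta_0|-CA^\gamma,
\]
where $C$ does not depend on $C'$. We choose $C'\ge C$. Then $|u(x,j)-\psi(k)|\le CK_n^\gamma\br{x,j-k}$ for all $(x,j)$, and the statement follows.
\end{proof}

Proposition \ref{lip}, applied on unit time intervals, bounds the local Lipschitz constants of $V_n(\cdot,j)$ in terms of $K_n$. Hence $(W^{(n)},V_n,K_n,(n-k)^{-1})$ is tight, with the topology of locally uniform convergence for $V_n$. By Skorokhod's theorem, we may assume that a subsequence converges almost surely. We call the limit $(W,U,K,0)$. Since $M^\gamma\le C\Xi$, Lemmas \ref{tight} and \ref{stab} show that
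\[
U(\cdot,j)=S_{j,j+1}U(\cdot,j+1)\quad\text{for all }j,\qquad U(0,0)=0,\qquad|U(\zeta)|\le CK^\gamma\br\zeta .
\]
Thus $U$ extends to an entire solution. The law of $(W^{(n)},V_n)$ is invariant under space shifts, and a unit time shift changes it by at most $2/n$ in total variation. So $U$ is stationary.

If we use the same $k$ for all $p\in\Pcal$, tightness holds in the countable product, and the whole family is stationary. It remains to prove \eqref{asym}.

\medskip
\textbf{3. The limit at large scales.} We claim that there is a shift invariant random vector $(\rho,\kappa)\in\R^N\times\R$ such that
\begin{equation}\label{rhokappa}
\EE\rho=p,\qquad\EE\kappa\le\Hb(p),\qquad U(x,j)=\rho\cdot x+\kappa j+o(|x|+|j|)\quad\text{a.s.}
\end{equation}
The argument is that of the shape theorems for cocycles, see for instance \cite{JNR}.

By dominated convergence, $\bar V_n\to\bar U$ pointwise. By \eqref{S1}, the negative parts of $\bar V_n(z,1)-\bar V_n(0,0)$ are uniformly integrable. Fatou's lemma and \eqref{mean} show that $\bar U(z,1)-\bar U(0,0)$ is integrable, and
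\begin{equation}\label{fatou}
\EE\big[\bar U(z,1)-\bar U(0,0)\big]\le p\cdot z+\Hb(p).
\end{equation}
By stationarity, all increments of $\bar U$ on $\Z^{N+1}$ are integrable. By Birkhoff's theorem, the limit
\[
\ell(\zeta)=\lim_{m\to\infty}\frac{\bar U(m\zeta)-\bar U(0)}m,\qquad\zeta\in\Z^{N+1},
\]
exists almost surely and in $L^1$. It is invariant under all lattice shifts, because $m^{-1}(\bar U(m\zeta+\zeta')-\bar U(m\zeta))\to0$ in probability. It is also additive. Indeed, $m^{-1}(\bar U(m\zeta+m\zeta')-\bar U(m\zeta))-\ell(\zeta')$ has the same law as $m^{-1}(\bar U(m\zeta')-\bar U(0))-\ell(\zeta')$, which tends to $0$. Hence $\ell(x,j)=\rho\cdot x+\kappa j$. Now \eqref{fatou} reads $\EE\rho\cdot z+\EE\kappa\le p\cdot z+\Hb(p)$ for all $z\in\Z^N$, which proves the first two claims in \eqref{rhokappa}.

Fix a large number $Q$. Given $\zeta=(x,j)$, let $m=\lceil\br\zeta/Q\rceil$, and choose $\zeta^\pm=(x^\pm,j^\pm)\in\Z^{N+1}$ with
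\[
|mx^\pm-x|\le\sqrt N\,m,\qquad m\le\pm(mj^\pm-j)\le2m .
\]
The points $\zeta^\pm$ belong to a finite set which depends only on $Q$. By \eqref{S1},
\[
\bar U(m\zeta^-)-C\big(m+\Xi(m\zeta^-)\big)\le\bar U(\zeta)\le\bar U(m\zeta^+)+C\big(m+\Xi(\zeta)\big).
\]
Using \eqref{Xigrowth}, we find $\limsup_{|\zeta|\to\infty}|\bar U(\zeta)-\ell(\zeta)|/\br\zeta\le C(1+|\rho|+|\kappa|)/Q$. As $Q$ is arbitrary, $\bar U=\ell+o(|\zeta|)$. By \eqref{S2}, $U\le\ell+o(|\zeta|)$.

For the opposite inequality, let $A_1=\sup|U(\zeta)|/\br\zeta$ and $A=1+2A_1+|\rho|+|\kappa|$. The minimum point $\zeta_1$ in \eqref{cone} exists, and $|\zeta_1-\zeta_0|\le2\br{\zeta_0}$. Therefore
\[
U(\zeta_0)\ge\ell(\zeta_1)+A|\zeta_1-\zeta_0|-o(|\zeta_0|)\ge\ell(\zeta_0)-o(|\zeta_0|),
\]
and \eqref{rhokappa} is proved.

\medskip
\textbf{4. Conclusion.} First, $(\rho,\kappa)$ is independent of $W$. To see this, condition on an event of positive probability determined by $(\rho,\kappa)$. The conditional law of $W$ is invariant under the time shift, and it is absolutely continuous with respect to the law of $W$. The latter is ergodic, so the two laws coincide.

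Let $q\in\mathbb Q^N$, and let $a$ be almost optimal for $u_n^q(0,0)$. By Lemma \ref{energy}, $\Eb|X_n|\le C_q(n+\Xi(0,0))$. We use $a$ as a competitor for $U$, and obtain from \eqref{rhokappa}
\[
0=U(0,0)\le J_{0,n}(0,a)+\Eb\,U(X_n,n)\le u_n^q(0,0)+\kappa n+C_q|\rho-q|\,n+o(n).
\]
Thus $\liminf_nu_n^q(0,0)/n\ge-\kappa-C_q|\rho-q|$. The left-hand side is a function of $W$, and by \eqref{crude} and Fatou's lemma its expectation is at most $-\Hb(q)$. Conditioning on $(\rho,\kappa)$, we get
\[
\Hb(q)\le\kappa+C_q|\rho-q|\qquad\text{a.s., for all }q\in\mathbb Q^N .
\]
Letting $q\to\rho$ gives $\Hb(\rho)\le\kappa$. Together with \eqref{rhokappa} and Jensen's inequality,
\[
\Hb(p)=\Hb(\EE\rho)\le\EE\,\Hb(\rho)\le\EE\kappa\le\Hb(p).
\]
Since $\Hb$ is strictly convex by Proposition \ref{convex}, we conclude that $\rho=p$ and $\kappa=\Hb(p)$ almost surely. This proves Theorem \ref{exist}. \qed

\section{A Liouville theorem}\label{sec:lio}

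From now on $N=1$. We fix $p\in\R$, and let $(U_q)_{q\in\Pcal}$ be given by Theorem \ref{exist} with $\Pcal=\mathbb Q\cup\{p\}$.

\begin{theorem}\label{liouville}
Almost surely, assertion \emph{(ii)} of Theorem \ref{main} holds for this function $U_p$, and $u-U_p$ is constant for every entire solution $u$ with slope $p$.
\end{theorem}

The next two lemmas are pathwise. We fix a realization for which \eqref{Xigrowth} holds and \eqref{asym} holds for all slopes in $\Pcal$. We also fix $R>0$. Constants may now depend on the realization, on $R$ and on the slopes involved. For $r<q$, let
\[
\vartheta(r,q)=-\frac{\Hb(q)-\Hb(r)}{q-r}.
\]
By strict convexity, $\vartheta(r,q)$ is strictly decreasing in $r$.

\begin{lemma}\label{local}
Let $r<q$ belong to $\Pcal$, and let $\theta>\vartheta(r,q)$. If $\phi_n$ is continuous and $0\le\phi_n\le n\,1_{[\theta n,\infty)}$, then for large $n$
\[
0\le S_{0,n}\big(U_q(\cdot,n)+\phi_n\big)-U_q(\cdot,0)\le Cn^{-1/2}\qquad\text{on }[-R,R].
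\]
\end{lemma}

\begin{proof}
The first inequality is the monotonicity of $S_{0,n}$. Let $w=U_q-U_r$ and $|x|\le R$. By \eqref{asym}, $w(y,n)=(q-r)(y-\vartheta(r,q)n)+o(n+|y|)$. Hence, for large $n$,
\begin{equation}\label{gap}
w(y,n)\ge w(x,0)+cn\qquad\text{for all }y\ge\theta n .
\end{equation}

Suppose first that $\sigma=0$. It is then enough to use deterministic controls. If such a control is optimal for $U_q(x,0)$ up to $\eta\le1$, then using it also for $U_r$ gives $w(X_n,n)\le w(x,0)+\eta$. By \eqref{gap}, $\phi_n(X_n)=0$ for large $n$. Letting $\eta\to0$, we see that the difference in the statement vanishes.

Let now $\sigma>0$, and let $U$ be either $U_q$ or $U_r$. Given $(y,t)$, choose an integer $m$ with $\br{y,t}\le m-t\le2\br{y,t}$. By \eqref{asym}, Proposition \ref{lip} applies on $[t,m]$ with a constant $A$ which does not depend on $(y,t)$. In view of \eqref{Xigrowth},
\begin{equation}\label{grad}
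|DU(y,t)|\le C_\eps\br{y,t}^\eps\qquad\text{for all }\eps>0 .
\end{equation}
By Remark \ref{strong}, $U-W$ is thus a strong solution of \eqref{hjv} on each strip. Let $b=H'_+(DU_q)$, where $H_+'$ is the right derivative of $H$. This is a Borel function, and $|b|\le C\br{y,t}^{1/2}$ by \eqref{H} and \eqref{grad}. So the equation
\[
dX_s=-b(X_s,s)\,ds+\sqrt{2\sigma}\,dB_s,\qquad X_0=x,
\]
has a global strong solution. The variable $\Gamma=\sup_{s\le n}\br{X_s,s}$ satisfies $\Gamma\le Cn\Gamma^{1/2}+C\sup_{s\le n}|B_s-B_0|$, whence
\[
\Gamma\le C\Big(n^2+\sup_{s\le n}|B_s-B_0|\Big).
\]
In particular $\Gamma$ has all moments, and $a_s=b(X_s,s)$ is an admissible control.

Let $\mathcal C$ be the random variable whose expectation is $J_{0,n}(x,a)$. We apply It\^o's formula to $U-W$ on each strip, and add the results:
\[
\mathcal C+U(X_n,n)=U(x,0)+\int_0^n\big(L(a_s)+H(DU)-a_sDU\big)ds+\sqrt{2\sigma}\int_0^nD(U-W)\,dB_s .
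\]
The integrands are evaluated at $(X_s,s)$. The first one is nonnegative by Fenchel's inequality, and it vanishes for $U=U_q$. This has two consequences. Taking expectations for $U=U_q$, we see that $a$ is optimal for $U_q(x,0)$, so that
\[
S_{0,n}\big(U_q(\cdot,n)+\phi_n\big)(x)-U_q(x,0)\le\Eb\,\phi_n(X_n)\le n\,\Pb(X_n\ge\theta n).
\]
Subtracting the identities for $U_q$ and $U_r$, we get
\[
w(X_n,n)\le w(x,0)+\sqrt{2\sigma}\int_0^nDw(X_s,s)\,dB_s .
\]
We now use \eqref{gap}, the Burkholder-Davis-Gundy inequality, and \eqref{grad} with $\eps=1/16$:
\[
\Pb(X_n\ge\theta n)\le\frac C{n^4}\,\Eb\Big(\int_0^n|Dw(X_s,s)|^2ds\Big)^2\le\frac C{n^2}\,\Eb\,\Gamma^{1/4}\le Cn^{-3/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{order}
Let $(g_n)$ have slope $p$, let $u_n=S_{0,n}g_n$, and let $r<p<q$ belong to $\Pcal$. Then, uniformly for $-R\le x_1<x_2\le R$,
\[
U_r(x_2,0)-U_r(x_1,0)-o(1)\le u_n(x_2)-u_n(x_1)\le U_q(x_2,0)-U_q(x_1,0)+o(1).
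\]
\end{lemma}

\begin{proof}
We prove the second inequality. The first one follows from it after the reflection $x\mapsto-x$, which preserves all the assumptions. Adding constants, we may suppose that
\[
g_n(y)=py+\Hb(p)n+o(n+|y|)=U_p(y,n)+o(n+|y|).
\]
By Lemma \ref{energy}, almost optimal controls from $[-R,R]$ satisfy $\Eb|X_n|\le Cn$, both for the datum $g_n$ and for the datum $U_p(\cdot,n)$. Using each of them as a competitor for the other problem, we find $u_n=U_p(\cdot,0)+o(n)$. So $d_n=U_q(\cdot,0)-u_n$ is $o(n)$, uniformly on $[-R,R]$.

Assume by contradiction that, along a subsequence, $d_n(x_1^n)-d_n(x_2^n)\ge2\delta>0$ for some points $-R\le x_1^n<x_2^n\le R$. Set $\ell_n=d_n(x_1^n)-\delta=o(n)$, and
\[
w_n(y)=U_q(y,n)-g_n(y)-\ell_n=(q-p)\big(y-\vartheta(p,q)n\big)+o(n+|y|).
\]
For large $n$, the function $w_n$ is negative near $-\infty$ and positive near $+\infty$, and all its zeros are of the form $\vartheta(p,q)n+o(n)$. Let $y_n$ be the smallest zero, and define
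\[
\phi_n=\max\{-w_n,0\}\,1_{[y_n,\infty)} .
\]
Then $\phi_n$ is continuous and $\sup\phi_n=o(n)$. Moreover, $w_n+\phi_n$ is negative on $(-\infty,y_n)$ and nonnegative on $[y_n,\infty)$. By Lemma \ref{sturm}, the function
\[
\tilde d_n=S_{0,n}\big(U_q(\cdot,n)+\phi_n\big)-u_n-\ell_n
\]
cannot be positive at $x_1^n$ and negative at $x_2^n$.

On the other hand, pick $q'\in\Pcal\cap(p,q)$. By strict convexity there is $\theta$ with $\vartheta(q',q)<\theta<\vartheta(p,q)$. For large $n$ we have $y_n\ge\theta n$, so Lemma \ref{local} applies to the pair $q'<q$. It gives $\tilde d_n=d_n-\ell_n+o(1)$ uniformly on $[-R,R]$. Therefore $\tilde d_n(x_1^n)\ge\delta-o(1)$ and $\tilde d_n(x_2^n)\le-\delta+o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
Let $r<p<q$ be rational. Lemma \ref{order} with $g_n=U_p(\cdot,n)$ shows that $U_q(\cdot,0)-U_p(\cdot,0)$ and $U_p(\cdot,0)-U_r(\cdot,0)$ are almost surely nondecreasing. Hence
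\[
\Theta_{r,q}=U_q(\cdot,0)-U_r(\cdot,0)
\]
has nonnegative stationary increments, and $\Theta_{r,q}(x)/x\to q-r$ by \eqref{asym}. By Birkhoff's theorem for nonnegative variables,
\[
\EE\big[\Theta_{r,q}(R)-\Theta_{r,q}(-R)\big]=2R(q-r)\qquad\text{for all }R\in\mathbb N .
\]
Choose rationals $r_i<p<q_i$ with $q_i-r_i\le2^{-i}$. Then, almost surely, $\Theta_{r_i,q_i}(R)-\Theta_{r_i,q_i}(-R)\to0$ as $i\to\infty$, for all $R$.

Fix a realization in this event, and any sequence $(g_n)$ with slope $p$. By Lemma \ref{order}, the increments on $[-R,R]$ of $S_{0,n}g_n$ and of $U_p(\cdot,0)$ both lie between those of $U_{r_i}(\cdot,0)$ and $U_{q_i}(\cdot,0)$, up to $o(1)$. So
\[
\limsup_{n\to\infty}\ \sup_{|x|\le R}\big|S_{0,n}g_n(x)-S_{0,n}g_n(0)-U_p(x,0)\big|\le\Theta_{r_i,q_i}(R)-\Theta_{r_i,q_i}(-R).
\]
Letting $i\to\infty$ gives (ii) for $k=0$. By stationarity, (ii) holds almost surely for all $k\in\Z$.

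Finally, let $u$ be an entire solution with slope $p$, and take $g_n=u(\cdot,n)$. Then $u(\cdot,k)-U_p(\cdot,k)$ is constant for each $k\in\Z$. Since the operators $S_{t,k}$ commute with the addition of constants, the constant does not depend on $k$, and the identity extends to all times.
\end{proof}

\section{Proof of Theorem \ref{main} and final remarks}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
Theorems \ref{exist} and \ref{liouville} give (i) and (ii) on an extension of the probability space. Choosing $g_n(x)=px$ in (ii), we have almost surely
\[
U_p(\cdot,k)-U_p(0,k)=\lim_{n\to\infty}\big(u_n^p(\cdot,k)-u_n^p(0,k)\big).
\]
The right-hand side is a measurable function of $(W_j)_{j\ge k}$. The values $U_p(0,k)$ are then determined by the equation and by $U_p(0,0)=0$. Thus $U_p$ agrees almost surely with a measurable function of $W$, and (i), (ii) are statements about $W$ alone. Disintegrating with respect to $W$, we see that they hold almost surely on the original space.
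\end{proof}

\begin{proof}[Proof of Corollary \ref{invariant}]
Let $g\in\Xcal_p$. By Lemma \ref{energy}, almost optimal controls for $S_{0,1}g(x)$ and for $u_1^p(x,0)$ satisfy $\Eb|X_1|\le C(1+|x|)$, with $C$ depending on $g$ and on the realization. Hence $S_{0,1}g(x)=u_1^p(x,0)+o(|x|)=px+o(|x|)$, and the chain stays in $\Xcal_p$.

Let $\mu_p$ be the law of $U_p(\cdot,0)$. It is concentrated on $\Xcal_p$, and it has stationary increments. The function $U_p(\cdot,1)-U_p(0,1)$ has law $\mu_p$ and is independent of $W_0$, so $\mu_p$ is invariant. After $n$ steps, the chain started from $g$ has the law of $S_{0,n}g-S_{0,n}g(0)$, which converges to $\mu_p$ by Theorem \ref{main} (ii). Integrating this convergence against any invariant probability measure on $\Xcal_p$ shows that the measure is $\mu_p$.
\end{proof}

\begin{remark}[On the null set]
The event of full probability in Theorem \ref{main} depends on $p$. This is natural: for the KPZ equation, there are random exceptional slopes at which the principle fails \cite{JRS}.
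\end{remark}

\begin{remark}[On the role of the assumptions]
Independence in time is used in Lemma \ref{greedy}, for ergodicity, and in Proposition \ref{convex}, where it allows us to translate the blocks separately. The last point is the main obstacle to treating general mixing forcings. The restriction $N=1$ enters only in Section \ref{sec:lio}, through the ordering of increments. We know no substitute for Lemma \ref{sturm} in higher dimension.
\end{remark}

\appendix
\section{Miscellaneous estimates}\label{app}

We begin with the bound on the forcing along trajectories. It is a variant of the estimates for greedy lattice animals in \cite{CGGK,Martin}, which needs independence in time only.

\begin{lemma}\label{greedy}
There is a field $\Xi$ with the properties listed at the beginning of Section \ref{sec:osc}.
\end{lemma}

\begin{proof}
Let $Y_j(x)=\sup_y\{M(y,j)^\gamma-|y-x|\}$. A union bound over unit cubes shows that $Y_j(x)$ has moments of all orders. The fields $Y_j$ are $1$-Lipschitz, homogeneous in space, and i.i.d. For a constant $C_0$ to be chosen and $k\le t<k+1$, set
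\[
\Xi(x,t)=1+\sup\Big\{\sum_{j=k}^{n-1}\big(Y_j(x_j)-|x_j-x_{j-1}|-C_0\big):\ n\ge k,\ x_{k-1}=x,\ x_k,\dots,x_{n-1}\in\R^N\Big\}.
\]
Then $\Xi\ge1$ is $1$-Lipschitz in $x$, its law is translation invariant, and $M^\gamma\le\Xi+C_0$.

We show that $\Xi(0,0)$ has all moments if $C_0$ is large. Replacing each $x_j$ by a nearest point of $\Z^N$ changes each term by a bounded amount, so it suffices to consider lattice paths. Say that $(z,j)$ is $i$-high if $Y_j(z)>2^i$, and let $\pi_i$ be the probability of this event. Define
\[
Z_i=1+\sum_{m\ge1}e^m\sum\exp\Big(-4^{-i}\Big(j_m+\sum_{l=1}^m|z_l-z_{l-1}|\Big)\Big).
\]
Here $z_0=0$, and the inner sum runs over all $i$-high lattice points $(z_1,j_1),\dots,(z_m,j_m)$ with $0\le j_1<\dots<j_m$. Let $\beta_i=\pi_i4^{i(N+1)}$, which decays faster than any power of $2^{-i}$. By independence in time, there is $i_0\ge1$ such that
\[
\EE Z_i-1\le\sum_{m\ge1}(C\beta_i)^m\le2C\beta_i\qquad\text{for }i\ge i_0 .
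\]
A lattice path with $n$ steps and length $\ell$ visits at most $\log Z_i+4^{-i}(n+\ell)$ points which are $i$-high. Since $Y\le2^{i_0}+\sum_{i\ge i_0}2^i1_{\{Y>2^i\}}$, along such a path
\[
\sum_{j=0}^{n-1}Y_j(x_j)\le(2^{i_0}+1)n+\ell+\sum_{i\ge i_0}2^i\log Z_i .
\]
For $r\ge1$ we have $(\log Z_i)^r\le C_r(Z_i-1)$. So the $L^r$ norm of the last sum is at most $C_r\sum_i2^i\beta_i^{1/r}<\infty$, and the claim follows.

It remains to prove \eqref{Fest}. Let $I_j$ be the nonempty intervals among $[j,j+1)\cap[t,T)$, of which there are at most $T-t+2$. Let $x_j$ be the position of $X$ at the left end of $I_j$, and let $o_j=\sup_{I_j}|X_s-x_j|$. Then
\[
\sum_j\sup_{s\in I_j}M(X_s,s)^\gamma\le\sum_j\big(Y_j(x_j)+o_j\big)\le\Xi(x,t)+C_0(T-t+2)+2\sum_jo_j .
\]
Moreover, $\Eb\sum_jo_j\le\Eb\int_t^T|a_s|\,ds+C(T-t+2)$. Two applications of Young's inequality give \eqref{Fest}.
\end{proof}

The next lemma is deterministic. By \eqref{Xigrowth}, it applies to almost every realization of the forcing. It also shows that $S_{t,n}g$ depends measurably on $(W,g)$.

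\begin{lemma}\label{stab}
Let $k<n$ be integers. Consider data $(\sigma,W,g)$ such that $\sigma\le K$ and $|g(x)|+M(x,s)^\gamma\le K(1+|x|)$ for $k\le s<n$. Let $u(\cdot,t)=S_{t,n}g$ for $k\le t<n$.
\begin{itemize}
\item[(i)] We have $|u(x,t)|\le C(1+|x|)$, with $C$ depending on $K$ and $n-k$. Suppose that $(\sigma^i,W^i,g^i)$ satisfy the assumption with the same $K$, that $\sigma^i\to\sigma$, that $W^i_j\to W_j$ in $C([0,1];C^4_{loc})$, and that $g^i\to g$ locally uniformly. Then $u^i\to u$ uniformly on bounded subsets of $\R^N\times[k,n)$.
\item[(ii)] We have $u(\cdot,t)\in\Xcal$, and $S_{t,n}g=S_{t,j}S_{j,n}g$ for all integers $j\in(t,n)$. On each strip, $u-W$ is continuous up to the boundary and is a viscosity solution of \eqref{hjv}.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Every control satisfies $\Eb\sup_s|X_s-x|^{\gamma'}\le C(1+\Lambda_{t,n})$. By the growth assumption and Young's inequality,
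\[
\Fcal_{t,n}+\Eb|g(X_n)|\le\delta\Lambda_{t,n}+C_\delta(1+|x|).
\]
This gives the bound on $u$, and allows us to restrict the infimum to controls with $\Lambda_{t,n}\le C(1+|x|)$. For such a control, let $X^i$ be the trajectory with viscosity $\sigma^i$, so that $X^i_s-X_s=(\sqrt{2\sigma^i}-\sqrt{2\sigma})(B_s-B_t)$. The random variables
\[
|g^i(X^i_n)-g(X_n)|+\sup_{t\le s<n}\sum_{l=0}^2|D^lW^i(X^i_s,s)-D^lW(X_s,s)|^\gamma
\]
tend to $0$ in probability and are bounded in $L^{\gamma'}$, uniformly with respect to the control and to $(x,t)$ in bounded sets. They therefore tend to $0$ in $L^1$, with the same uniformity. By H\"older's inequality the costs converge uniformly, and so do their infima.

(ii) Suppose first that $g$ is Lipschitz and that $W$ has compact support in $x$. If controls are restricted to $|a|\le R$, the assertions are the classical dynamic programming principle and viscosity characterization of the value function \cite[Chapters II, IV, V]{FS}. The Hamiltonian is then $H_R(\xi)=\sup_{|a|\le R}(a\cdot\xi-L(a))$. The energy of almost optimal controls is bounded independently of $x$ and $R$. Using the same control at two points, we get a Lipschitz bound in $x$ which does not depend on $R$. On any bounded set $H_R=H$ for large $R$, so by uniqueness of viscosity solutions the value function does not depend on $R$ when $R$ is large. Since every control can be approximated by bounded ones, it equals $u$.

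In general, we multiply $W$ by cut-off functions $\chi(x/i)$, and approximate $g$ by Lipschitz functions with a uniform linear bound. The assertions pass to the limit by (i) and by the stability of viscosity solutions.
\end{proof}

\begin{remark}\label{classical}
Let $v$ be a classical solution of \eqref{hjv} on a strip, continuous up to the final time, with $|v|\le C(1+|x|)$. Then $v$ is given by \eqref{value}. Indeed, let $1<\beta<\gamma'$. For large $K$, the function
\[
\varphi=-(j+2-t)\big((1+|x|^2)^{\beta/2}+K\big)
\]
is a strict subsolution which lies below $v$. By convexity of $H$, $(1-\eps)v+\eps\varphi$ is a strict subsolution and $(1+\eps)v-\eps\varphi$ is a strict supersolution. They tend superlinearly to $-\infty$ and $+\infty$ respectively. Using them as test functions, we see that they enclose the viscosity solution of Lemma \ref{stab}. We conclude by letting $\eps\to0$.
\end{remark}

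\begin{remark}\label{strong}
For $\sigma>0$ we use three standard facts.
\begin{itemize}
\item A continuous viscosity solution of $-\partial_tv-\sigma\Delta v+F(x,t,Dv)=0$, with $F$ continuous and Lipschitz in its last variable, belongs to $W^{2,1}_{r,loc}$ for all $r<\infty$ and solves the equation almost everywhere \cite{CKS}. This applies to \eqref{hjv} whenever $Dv$ is locally bounded, after modifying $H$ outside a ball.
\item The one-dimensional equation $dX=-b(X,s)ds+\sqrt{2\sigma}\,dB$, with $b$ bounded and Borel, has a unique strong solution \cite{Zvonkin}, which is a strong Markov process. By localization, the same holds if $b$ has at most linear growth.
\item It\^o's formula holds along such processes for functions in $W^{2,1}_{r,loc}$ with $r$ large \cite[Section 2.10]{Krylov}.
\end{itemize}
\end{remark}

We end with the Sturm property used in Lemma \ref{order}. Its proof is the coincidence argument of Karlin and McGregor \cite{KM}. We say that $w:\R\to\R$ \emph{crosses upwards} if there are no points $x_1<x_2$ with $w(x_1)>0>w(x_2)$.

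\begin{lemma}\label{sturm}
Let $N=1$, $n\ge1$ and $g_1,g_2\in\Xcal$. If $g_1-g_2$ crosses upwards, then so does $S_{0,n}g_1-S_{0,n}g_2$.
\end{lemma}

\begin{proof}
The property is preserved by pointwise limits. It is also preserved by piecewise linear interpolation on a finite grid, with constant extension outside the grid. By Lemma \ref{stab} (i), we may therefore assume that $\sigma>0$, that $g_1,g_2$ are bounded and Lipschitz, and that $W$ has compact support in $x$.

The two solutions are then bounded, and Lipschitz in $x$. Their difference $w$ is continuous across integer times. By Remark \ref{strong}, on each strip it is a strong solution of
\[
-\partial_tw-\sigma\partial_{xx}w+b\,\partial_xw=0,
\]
where $b$ is a bounded Borel function, namely a difference quotient of $H$. Let $Z^x$ solve $dZ=-b\,ds+\sqrt{2\sigma}\,dB$ with $Z_0^x=x$, and let $w_\pm$ be the positive and negative parts of $g_1-g_2$. Then
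\[
w(x,0)=P_+(x)-P_-(x),\qquad P_\pm(x)=\Eb\,w_\pm(Z^x_n)\ge0 .
\]
Let $x_1<x_2$, and take $Z^{x_1}$ and $Z^{x_2}$ independent. If $w_+(Z^{x_1}_n)\,w_-(Z^{x_2}_n)>0$, then $Z_n^{x_1}>Z_n^{x_2}$, so the two paths have met. By the strong Markov property, exchanging the paths after their first meeting does not change their joint law. Hence
\[
P_+(x_1)P_-(x_2)\le P_-(x_1)P_+(x_2).
\]
This is incompatible with $P_+(x_1)>P_-(x_1)$ and $P_-(x_2)>P_+(x_2)$.
\end{proof}

\end{document}
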